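\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,enumerate}
\usepackage[UKenglish]{babel}
\usepackage{lmodern}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ann}{\mathbb{A}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\der}{\,\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\div}{\operatorname{div}}
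\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}

\title[The anisotropic $p$-Calder\'on problem in the plane]{The anisotropic Calder\'on problem for $p$-Laplace type equations in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for $p\neq2$ the Dirichlet-Neumann map of a planar equation $\div\nabla_\xi W(x,\nabla u)=0$ of $p$-Laplace type determines the energy density $W$ up to a bi-Lipschitz change of variables fixing the boundary. The density is only measurable in $x$, and it need not be isotropic, homogeneous or even in the gradient. In particular, the $p$-Laplacian determines a measurable Riemannian metric, including its conformal factor. The proof does not use linearization. It is based on boundary voltages which make a prescribed part of the unknown medium act as a perfect conductor.
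\end{abstract}

\maketitle

\section{Introduction}

We study Calder\'on's inverse problem for planar media in which the current depends on the electric field in a nonlinear and anisotropic way. Let $\Omega\subset\R^2$ be a bounded Lipschitz domain and let $1<p<\infty$. The medium is described by an energy density $W(x,\xi)$, measurable in $x\in\Omega$ and $C^1$ in $\xi\in\R^2$, and the current law is $\A=\nabla_\xi W$. We write $W\in\W_p(\Omega)$ if $W(x,0)=0$, $\A(x,0)=0$, and for some $C_0\geq1$, almost every $x$ and all $\xi\ne\eta$,
\begin{equation}\label{eq:structure}
\begin{split}
(\A(x,\xi)-\A(x,\eta))\cdot(\xi-\eta)&\geq C_0^{-1}(\abs\xi+\abs\eta)^{p-2}\abs{\xi-\eta}^2,\\
\abs{\A(x,\xi)-\A(x,\eta)}&\leq C_0(\abs\xi+\abs\eta)^{p-2}\abs{\xi-\eta}.
\end{split}
\end{equation}
These are the usual structure conditions for equations of $p$-Laplace type. The basic example is $W=\frac1p\sigma(x)\abs\xi^p$ with $\sigma\in L^\infty_+(\Omega)$, that is, with $\sigma$ measurable and bounded above and below by positive constants. The class also contains the $p$-energies of measurable Riemannian metrics and of uniformly smooth and convex Finsler metrics, as well as many non-homogeneous laws.

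For $f\in X:=W^{1,p}(\Omega)/W^{1,p}_0(\Omega)$ the problem
\begin{equation}\label{eq:main}
\begin{cases}\div\A(x,\nabla u)=0&\text{in }\Omega,\\ u=f&\text{on }\partial\Omega\end{cases}
\end{equation}
has a unique weak solution $u^f$, which minimizes $\int_\Omega W(x,\nabla u)\der x$ among functions with boundary value $f$. The boundary measurements are given by the Dirichlet-Neumann (DN) map
\[
\Lambda_W:X\to X',\qquad \ip{\Lambda_W(f)}{g}=\int_\Omega\A(x,\nabla u^f)\cdot\nabla g\der x .
\]
There is an evident obstruction to recovering $W$. If $\Psi:\ol\Omega\to\ol\Omega$ is a bi-Lipschitz homeomorphism fixing $\partial\Omega$ pointwise, then
\[
(\Psi^*W)(y,\xi):=W\big(\Psi(y),D\Psi(y)^{-T}\xi\big)\abs{\det D\Psi(y)}
\]
has the same DN map as $W$. Our main result says that for $p\ne2$ there is no other obstruction.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain, let $1<p<\infty$ with $p\neq2$, and let $W_1,W_2\in\W_p(\Omega)$. Then $\Lambda_{W_1}=\Lambda_{W_2}$ if and only if $W_2=\Psi^*W_1$ almost everywhere for some bi-Lipschitz homeomorphism $\Psi:\ol\Omega\to\ol\Omega$ which is the identity on $\partial\Omega$.
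\end{theorem}

We record two special cases. In the linear theory a metric on a surface can only be recovered up to a conformal factor. This ambiguity disappears for $p\neq2$.

\begin{corollary}\label{cor:metric}
Let $p\ne2$, and let $g_1,g_2$ be bounded, measurable and uniformly positive Riemannian metrics on $\Omega$. If the densities $\frac1p\abs\xi_{g_j}^p\sqrt{\det g_j}$ have the same DN map, then $g_2=\Psi^*g_1$ for some $\Psi$ as in theorem~\ref{thm:main}.
\end{corollary}

\begin{corollary}\label{cor:isotropic}
Let $p\neq2$, and let $W_1,W_2\in\W_p(\Omega)$ depend only on $x$ and $\abs\xi$. If $\Lambda_{W_1}=\Lambda_{W_2}$, then $W_1=W_2$ almost everywhere. This applies in particular to the equation $\div(\sigma\abs{\nabla u}^{p-2}\nabla u)=0$ with $\sigma\in L^\infty_+(\Omega)$.
\end{corollary}

Let us describe the method. By duality it is enough to treat $p>2$. A perturbation of a solution $u$ then feels a conductivity of size $\abs{\nabla u}^{p-2}$. If $\nabla u$ is very large on a set $K$ and very small elsewhere, then $K$ acts on the perturbation as a perfect conductor, while the rest of the medium keeps its original law. The quantity
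\[
\tau\mapsto E(u_\tau+f)-E(u_\tau)-\ip{\Lambda_W(u_\tau)}{f},
\]
where $E$ is the minimal energy, is known from the data. Along a suitable family of solutions $u_\tau$ it gives the energy of $f$ in the medium with the conductor $K$ inserted. We call $K$ a virtual conductor.

The first step is to construct such solutions in an arbitrary measurable medium (theorem~\ref{thm:localized}). We use the exponential solutions of Wolff~\cite{Wolff} as polar coordinates for the potential and its stream function. The resulting phases solve a degenerate nonlinear Beltrami equation, and their high frequency limits are uniformly quasiregular. A fixed point argument with feedback places the conductor where we want it, although the conformal structure of the limit is not known in advance.

In the second step we show that if two media have the same DN map, then each virtual conductor in one of them has a partner in the other (theorem~\ref{thm:conductor}). Placing conductors along level sets, we obtain an energy preserving correspondence between monotone functions in the two media (theorem~\ref{thm:transfer}). Finally we prove that this correspondence is composition with a map $\Psi$.

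For the linear conductivity equation the problem goes back to Calder\'on \cite{Calderon}. Bounded measurable conductivities in the plane were treated by Astala and P\"aiv\"arinta~\cite{AP}, and anisotropic ones by Astala, Lassas and P\"aiv\"arinta~\cite{ALP}. Theorem~\ref{thm:main} is a nonlinear counterpart of the latter result. In three dimensions, a recent preprint~\cite{OpenAI} gives counterexamples to uniqueness for bounded measurable linear conductivities. Quasilinear equations with smooth coefficients and non-degenerate ellipticity have been studied by linearization, see for instance \cite{SunUhlmann,HervasSun}.

For the $p$-conductivity equation, boundary determination is due to Salo and Zhong~\cite{SZ} and Brander~\cite{Brander}. Brander, Kar and Salo~\cite{BKS} and Brander, Harrach, Kar and Salo~\cite{BHKS} recovered the convex hull of an inclusion in a constant background. The paper~\cite{BHKS}, which is our starting point, allows measurable perturbations of one sign and points out the lack of localized potentials for the nonlinear equation. Guo, Kar and Salo~\cite{GKS} proved uniqueness for ordered Lipschitz conductivities in the plane. The result closest to ours is that of C\^arstea and Feizmohammadi~\cite{CF}, who proved uniqueness for smooth scalar conductivities in the plane. Smooth scalar conductivities in higher dimensions have recently been treated by Lin and Lin~\cite{LinLin} and by Qiu, Xu, Zhao and Zhou~\cite{QXZZ}; the latter authors also report an independent preprint of Colbrook. The works \cite{CF,LinLin,QXZZ} linearize at a solution without critical points. In our setting the gradient of a solution is in general neither bounded nor bounded away from zero, and the unknown is a function of both $x$ and $\xi$.

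Several of our ideas have precedents. Writing the phase of an exponential solution as a solution of a nonlinear Beltrami equation comes from \cite{AP}, and our existence proof follows the scheme of \cite[chapter 8]{AIM} together with Minty's monotonicity method~\cite{Minty}. Modulated Wolff solutions for smooth conductivities are constructed in~\cite{QXZZ} by asymptotic expansions. We use our solutions much as localized potentials~\cite{Gebauer} are used in the monotonicity method~\cite{HU}. Perfect conductors also arise as large data limits in~\cite{Signature}, where their location is fixed by materials with different growth exponents. The passage from preserved disjointness to a point map is reminiscent of Lamperti's description of the isometries of $L^p$ for $p\neq2$~\cite{Lamperti}.

The paper is organized as follows. Section~\ref{sec:prelim} contains the reduction to a disc, the duality and the Wolff coordinates. Localized potentials are constructed in section~\ref{sec:localized}, and section~\ref{sec:conductors} turns them into virtual conductors. Section~\ref{sec:transfer} deals with monotone functions, and the results stated above are proved in section~\ref{sec:change}.

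\section{Notations and preliminaries}\label{sec:prelim}

We identify $\R^2$ with $\C$, so that $\xi\cdot\eta=\re(\xi\ol\eta)$. For a map $\psi=(\psi^1,\psi^2)$ we write $\abs{D\psi}=\abs{\psi_z}+\abs{\psi_{\bar z}}$ and
\[
J_\psi=\det D\psi=\nabla\psi^1\cdot(-i\nabla\psi^2)=\abs{\psi_z}^2-\abs{\psi_{\bar z}}^2 .
\]
Let $B_r$ be the disc of radius $r$ centred at the origin, and put $B=B_2$, $\Ann=B_3\setminus\ol{B_1}$ and $p'=p/(p-1)$. After a dilation we may assume $\ol\Omega\subset B_1$. We extend all densities by $\abs\xi^p/p$ outside $\Omega$, and we often omit the variable $x$.

\subsection{Energies and equivalent densities}

By \eqref{eq:structure}, the quantities $W(\xi)$, $\A(\xi)\cdot\xi$ and $\abs{\A(\xi)}^{p'}$ are all comparable to $\abs\xi^p$. A $W$-solution is a weak solution of $\div\A(\nabla u)=0$ in $W^{1,p}_\loc$. Such solutions are continuous~\cite{Serrin}.

On the disc $B$ we write $\E(w)=\int_BW(\nabla w)\der x$, we let $E(f)$ be the minimum of $\E$ over $f+W^{1,p}_0(B)$, and we let $\Lambda$ be the DN map. A subscript $j$ refers to the density $W_j$. Put
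\[
R(\xi,\eta)=W(\xi+\eta)-W(\xi)-\A(\xi)\cdot\eta\geq0 .
\]
If $u\in W^{1,p}(B)$ is a solution and $f\in W^{1,p}(B)$, the weak formulation gives
\begin{equation}\label{eq:bregman}
E(u+f)-E(u)-\ip{\Lambda(u)}{f}=\min_{w\in f+W^{1,p}_0(B)}\int_BR(\nabla u,\nabla w)\der x .
\end{equation}
In particular $\Lambda$ is the G\^ateaux derivative of $E$, and so $\Lambda$ determines $E$. For $p>2$, integrating \eqref{eq:structure} along segments gives
\begin{equation}\label{eq:R}
R(\xi,\eta)\geq c\big(\abs\eta^p+\abs\xi^{p-2}\abs\eta^2\big),\qquad
\abs{R(\xi,\eta)-W(\eta)}\leq C\abs\xi(\abs\xi+\abs\eta)^{p-1}.
\end{equation}

\begin{definition}[Equivalent densities]
Two densities in $\W_p(\C)$ are equivalent if they agree outside $B_1$ and if, for every $r>1$, each solution in $B_r$ for one of them agrees in $B_r\setminus\ol{B_1}$ with a solution in $B_r$ for the other.
\end{definition}

\begin{lemma}\label{lem:equivalent}
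\begin{enumerate}[(a)]
\item If $\Lambda_{W_1}=\Lambda_{W_2}$ on $\Omega$, then the extended densities are equivalent, and the two solutions in the definition can be chosen to agree outside $\ol\Omega$.
\item Equivalent densities satisfy $\Lambda_1=\Lambda_2$ and $E_1=E_2$ on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Given a $W_1$-solution $u_1$ in $B_r$, replace it in $\Omega$ by the $W_2$-solution with the same boundary value, and call the result $u_2$. For $\chi\in C_c^\infty(B_r)$ the integrals of $\A_j(\nabla u_j)\cdot\nabla\chi$ for $j=1,2$ agree both over $\Omega$ and over its complement. Thus $u_2$ is a $W_2$-solution.

(b) Apply the definition with $r=2$, and compute the DN maps with test functions vanishing near $\ol{B_1}$.
\end{proof}

\subsection{Stream functions and duality}

A \emph{$W$-pair} is a map $F=(u,v)$ with $u\in W^{1,p}_\loc$, $v\in W^{1,p'}_\loc$ and
\[
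-i\nabla v=\A(\nabla u).
\]
Every solution in a disc is the first component of a pair, and $v$ is unique up to a constant. The Jacobian $J_F=\nabla u\cdot\A(\nabla u)$ is comparable to $\abs{\nabla u}^p+\abs{\nabla v}^{p'}$.

Let $W^*$ be the Legendre transform of $W$ in $\xi$, and put $W^\flat(x,\eta)=W^*(x,-i\eta)$. The inverse of $\A(x,\cdot)$ satisfies \eqref{eq:structure} with exponent $p'$, so $W^\flat\in\W_{p'}$. Moreover, $(u,v)$ is a $W$-pair if and only if $(v,-u)$ is a $W^\flat$-pair. In particular pairs are continuous. Since annuli are connected, the duals of equivalent densities are equivalent. If $\Psi$ is bi-Lipschitz and orientation preserving, the identity $D\Psi(-i\eta)=-iJ_\Psi D\Psi^{-T}\eta$ gives
\begin{equation}\label{eq:dualpull}
(\Psi^*W)^\flat=\Psi^*(W^\flat).
\end{equation}
\emph{Unless stated otherwise, we assume from now on that $p>2$.}

\begin{lemma}\label{lem:jacobian}
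Let $F$ be a pair in an open set $U$, and let $G=(G^1,G^2)$ be locally of the form $\Theta\circ F$ with $\Theta$ smooth. Then $G\in W^{1,p'}_\loc(U)$, $J_G\in L^1_\loc(U)$, and
\begin{equation}\label{eq:jacobian}
\int\chi J_G\der x=-\int G^1\nabla\chi\cdot(-i\nabla G^2)\der x,\qquad\chi\in C_c^\infty(U).
\end{equation}
\end{lemma}
\begin{proof}
By a partition of unity we may use a single $\Theta$. The identity holds for $\Theta\circ F_\eps$, where $F_\eps$ is a mollification of $F$. Locally, $F_\eps\to F$ uniformly and in $W^{1,p}\times W^{1,p'}$, so $J_{F_\eps}\to J_F$ in $L^1$ and we may pass to the limit.
\end{proof}

\subsection{Quasiregular maps and the maximum principle}\label{subsec:qr}

We use the following standard facts from \cite[chapters 3--5]{AIM}.

A map $\psi\in W^{1,2}_\loc$ is $Q$-quasiregular if $\abs{D\psi}^2\leq QJ_\psi$ almost everywhere. Such a map is continuous. If it is nonconstant on a domain, then it is open, $J_\psi>0$ almost everywhere, and preimages of null sets are null.

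For $g\in L^q(B_3)$, $1<q<\infty$, extended by zero, the Cauchy transform $\mathcal Cg$ is holomorphic outside $\ol{B_3}$, is $O(1/z)$ at infinity, and satisfies $(\mathcal Cg)_{\bar z}=g$ and $(\mathcal Cg)_z=\mathcal Sg$. The operator $\mathcal C:L^q(B_3)\to W^{1,q}(B_4)$ is bounded, and the Beurling transform $\mathcal S$ is an isometry of $L^2(\C)$.

Let $\mathcal Q$ be the set of $Q$-quasiconformal homeomorphisms $\phi=z+O(1/z)$ of $\C$ which are conformal outside $\ol{B_3}$. This set is compact for locally uniform convergence, and its elements are determined by their Beltrami coefficients $\phi_{\bar z}/\phi_z$. By Stoilow factorization, a $Q$-quasiregular map of $\C$ which is holomorphic outside $\ol{B_3}$ has the form $h\circ\phi$ with $h$ entire and $\phi\in\mathcal Q$.

We say that a continuous real function \emph{satisfies the maximum principle} if on every closed disc in its domain both its maximum and its minimum are attained on the boundary circle.

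\begin{lemma}\label{lem:uniform}
Let $g_k$ satisfy the maximum principle in $B_3$ and converge weakly to $g$ in $W^{1,q}(B_3)$, where $q>1$. Then the $g_k$ are locally uniformly bounded. If $g$ is continuous, the convergence is locally uniform.
\end{lemma}
\begin{proof}
On a circle one has $\norm f_{L^\infty}\leq\eps\norm{f'}_{L^q}+C_\eps\norm f_{L^1}$. Let $\ol{B(z,2r)}\subset B_3$. Apply this inequality to $g_k-g$ on the circles $\Gamma_t=\partial B(z,t)$ and integrate over $r<t<2r$. By Rellich's theorem, $\int_r^{2r}\norm{g_k-g}_{L^\infty(\Gamma_t)}\der t\to0$. The maximum principle now gives, for every constant $c$,
\[
\limsup_{k\to\infty}\sup_{B(z,r)}\abs{g_k-c}\leq\frac1r\int_r^{2r}\norm{g-c}_{L^\infty(\Gamma_t)}\der t<\infty .
\]
For the second claim take $c=g(z)$ and $r$ small, and cover a compact set by finitely many such discs.
\end{proof}

\subsection{Wolff coordinates}

There is a smooth periodic function $b$ such that $a:=b+ib'$ never vanishes and $e^sb(\theta)$ is a $p$-harmonic function of $s+i\theta$; see \cite{Wolff} and \cite[lemma 3.1]{BKS}. This means that $(\abs a^{p-2}b')'+(p-1)\abs a^{p-2}b=0$. Put $b_*=-\abs a^{p-2}b'/(p-1)$ and
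\[
P(s+i\theta)=\big(e^sb(\theta),\,e^{(p-1)s}b_*(\theta)\big).
\]
Then $\nabla P^1=e^sa$ and $\nabla P^2=ie^{(p-1)s}\abs a^{p-2}a$, so $J_P>0$. Neither $b$ nor $b_*$ vanishes identically. Since $\abs{P^1}+\abs{P^2}^{1/(p-1)}$ is comparable to $e^s$, the map $P$ induces a proper local diffeomorphism from a cylinder to $\R^2\setminus\{0\}$. Hence $P:\C\to\R^2\setminus\{0\}$ is a covering map, and so is
\[
P_\tau(\zeta):=\big(P^1(\tau\zeta),\,\tau^{p-2}P^2(\tau\zeta)\big),\qquad\tau>0 .
\]

\begin{definition}[Phase]
A $\tau$-phase for $W$ is a continuous map $\psi:B_3\to\C$ such that $(u,v)=P_\tau\circ\psi$ is a $W$-pair.
\end{definition}

To a map $\psi$ we associate the functions
\begin{equation}\label{eq:XY}
\begin{gathered}
m=\tau e^{\tau\re\psi}\abs{a(\tau\im\psi)},\qquad\nu=\frac{a}{\abs a}(\tau\im\psi),\\
X=\ol{\psi_z}\,\nu+\psi_{\bar z}\,\ol\nu,\qquad Y=\ol{\psi_z}\,\nu-\psi_{\bar z}\,\ol\nu .
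\end{gathered}
\end{equation}
The chain rule for $(u,v)=P_\tau\circ\psi$ gives
\begin{equation}\label{eq:chain}
\nabla u=mX,\qquad-i\nabla v=m^{p-1}Y,\qquad J_\psi=X\cdot Y .
\end{equation}
Thus a phase satisfies $Y=\A^m(X)$, where $\A^m(x,\xi):=m^{1-p}\A(x,m\xi)$ obeys \eqref{eq:structure} with the same constant for every $m>0$. Consequently
\begin{equation}\label{eq:phasebounds}
c\abs X^p\leq J_\psi\leq C\abs X^p,\qquad\abs{D\psi}\leq C(\abs X+\abs X^{p-1}),\qquad\abs{D\psi}^{p'}\leq C(1+J_\psi).
\end{equation}

Both components of a phase satisfy the maximum principle. Indeed, suppose $\re\psi<t$ on the boundary of a disc. Let $\Phi$ be smooth, with $\Phi=0$ on $(-\infty,t]$ and $\Phi'>0$ on $(t,\infty)$. Lemma~\ref{lem:jacobian} with $G=(\Phi(\re\psi),\im\psi)$ shows that $\Phi'(\re\psi)J_\psi$ has integral zero over the disc. By \eqref{eq:phasebounds}, $(\re\psi-t)_+$ has zero gradient there, so it vanishes. The other three cases are the same.

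\section{Localized potentials}\label{sec:localized}

In this section $W_1$ and $W_2$ are equivalent densities.

\begin{theorem}\label{thm:localized}
Let $K,L\subset\ol B$ be disjoint compact sets such that $\C\setminus(K\cup L)$ is connected. Then there are $\tau_k\to\infty$ and $\tau_k$-phases $\psi_{j,k}$ for $W_j$, $j=1,2$, with the following properties.
\begin{enumerate}[(a)]
\item $\psi_{1,k}=\psi_{2,k}$ in $\Ann$, and $\sup_k\int_{B_3}J_{\psi_{j,k}}\der x<\infty$.
\item $\psi_{j,k}$ converges weakly in $W^{1,p'}(B_3)$ and locally uniformly to a nonconstant quasiregular map $\psi_j$.
\item $\re\psi_1>0$ on $K$ and $\re\psi_1<0$ on $L$.
\end{enumerate}
\end{theorem}

Before the proof we explain what this means for the solutions.

\begin{corollary}\label{cor:localized}
Suppose that (a) and (b) hold. Fix $j$ and omit it from the notation, and put $(u_k,v_k)=P_{\tau_k}\circ\psi_k$ and $s=\re\psi$.
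\begin{enumerate}[(i)]
\item On each compact set $Z\subset\{s<0\}$, the functions $u_k$ and $v_k$ tend to zero uniformly and $\norm{\nabla u_k}_{L^p(Z)}\to0$.
\item On each nonempty open subset of $\{s>0\}$, both $\sup\abs{u_k}$ and $\sup\abs{v_k}$ tend to infinity.
\item If $w_k\rightharpoonup w$ in $W^{1,p}(B)$ and $\int_B\abs{\nabla u_k}^{p-2}\abs{\nabla w_k}^2\der x$ is bounded, then $\nabla w=0$ almost everywhere in $B\cap\{s>0\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
On $Z$ the factor $m_k$ from \eqref{eq:XY} is exponentially small, and $X_k$ is bounded in $L^p$. This gives (i). Since $\psi$ is open, $\tau_k\im\psi_k$ runs through a full period of $b$ on any given disc when $k$ is large. This gives (ii).

For (iii) let $\chi\in C_c^\infty(B\cap\{s>0\})$ and $Z=\supp\chi$. Now $m_k\to\infty$ uniformly on $Z$, so $\int_Z\abs{X_k}^{p-2}\abs{\nabla w_k}^2\to0$. By Cauchy--Schwarz and the $L^p$ bound on $X_k$, we get $\int_Z\abs{X_k}^{p-1}\abs{\nabla w_k}\to0$. As $\abs{D\psi_k}\leq\delta+C_\delta\abs{X_k}^{p-1}$ for every $\delta>0$, it follows that $\int_Z\abs{D\psi_k}\abs{\nabla w_k}\to0$. On the other hand $w_k\to w$ uniformly, so for $l=1,2$
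\[
\int\chi\nabla w_k\cdot i\nabla\psi_k^l\der x=-\int w_k\nabla\chi\cdot i\nabla\psi_k^l\der x\to\int\chi\nabla w\cdot i\nabla\psi^l\der x .
\]
Hence $\nabla w$ is orthogonal to $i\nabla\psi^1$ and $i\nabla\psi^2$ almost everywhere in $B\cap\{s>0\}$. These vectors are independent because $J_\psi>0$ almost everywhere.
\end{proof}

\begin{corollary}\label{cor:separate}
Let $W\in\W_p(\C)$ with $1<p<\infty$ and $p\neq2$. Let $U\subset B$ be open and let $\Theta:U\to\ol B$ be continuous. If $u\circ\Theta=u$ in $U$ for all $W$-solutions $u$ in $B_3$, then $\Theta$ is the identity.
\end{corollary}
\begin{proof}
Suppose $\Theta(x)\neq x$. Apply theorem~\ref{thm:localized} with $K=\{x\}$ and $L=\{\Theta(x)\}$, taking both densities to be $W$ if $p>2$ and $W^\flat$ if $p<2$. Corollary~\ref{cor:localized} gives $W$-solutions, namely $u_k$ or $-v_k$, which tend to zero near $\Theta(x)$ and are unbounded on every neighbourhood of $x$. This is a contradiction.
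\end{proof}

The proof of theorem~\ref{thm:localized} requires three lemmas. The first shows that the degeneracy in \eqref{eq:phasebounds} disappears in the high frequency limit.

\begin{lemma}\label{lem:compact}
Let $\psi_k$ be $\tau_k$-phases for $W$, where $\tau_k\to\infty$, and suppose that $\int_{B_3}(\abs{\psi_k}+J_{\psi_k})\der x$ is bounded. Then a subsequence converges weakly in $W^{1,p'}(B_3)$ and locally uniformly to a $Q$-quasiregular map $\psi\in W^{1,2}(B_3)$, where $Q$ depends only on $p$ and $C_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:phasebounds} a subsequence converges weakly in $W^{1,p'}(B_3)$ to some $\psi$. It is locally bounded by lemma~\ref{lem:uniform}, so it also converges in $L^p_\loc$. By \eqref{eq:jacobian}, the functions $J_{\psi_k}\geq0$ converge as distributions to the finite measure $\mu$ given by
\begin{equation}\label{eq:mu}
\int\chi\der\mu=-\int\psi^1\nabla\chi\cdot(-i\nabla\psi^2)\der x .
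\end{equation}

We now retune the Wolff coordinates to a different frequency. The vector field $-(DP)^{-1}(0,P^2)$ is smooth, independent of $s$ and periodic in $\theta$. Its flow $\Theta_t$ satisfies $P\circ\Theta_t=(P^1,e^{-t}P^2)$, and for fixed $t$ both $\Theta_t-\mathrm{id}$ and $D\Theta_t$ are bounded. Fix $\lambda>0$, and put $\beta=\lambda^{p-2}$ and $\tilde\psi_k=\tau_k^{-1}\Theta_{\log\beta}(\tau_k\psi_k)$. Then $\tilde\psi_k-\psi_k\to0$ uniformly and $D\tilde\psi_k$ is bounded in $L^{p'}$. Lemma~\ref{lem:jacobian} applies to $\tilde\psi_k$, so $J_{\tilde\psi_k}$ converges to the same measure $\mu$.

If $P_{\tau_k}\circ\psi_k=(u_k,v_k)$, then $P_{\tau_k}\circ\tilde\psi_k=(u_k,v_k/\beta)$. By \eqref{eq:chain}, the functions associated with $\tilde\psi_k$ satisfy $\beta\tilde Y=\A^{\tilde m}(\tilde X)$. Writing $\abs{\tilde X}=\lambda\rho$, we obtain
\[
J_{\tilde\psi_k}\geq c\lambda^2\rho^p,\qquad\abs{D\tilde\psi_k}\leq C\lambda(\rho+\rho^{p-1})\leq C\lambda(1+\rho^p).
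\]
Hence $\lambda\abs{D\tilde\psi_k}\leq C_1(\lambda^2+J_{\tilde\psi_k})$, where $C_1$ depends only on $p$ and $C_0$. Let $\mu_a$ be the density of the absolutely continuous part of $\mu$. By weak lower semicontinuity,
\[
\lambda\abs{D\psi}\leq C_1(\lambda^2+\mu_a)\quad\text{almost everywhere}.
\]
This holds simultaneously for all rational $\lambda>0$, and optimizing gives $\abs{D\psi}^2\leq4C_1^2\mu_a$. Thus $\psi\in W^{1,2}(B_3)$, and then \eqref{eq:mu} shows that $\mu=J_\psi\der x$. So $\psi$ is $4C_1^2$-quasiregular. In particular it is continuous, and lemma~\ref{lem:uniform} gives locally uniform convergence.
\end{proof}

Next we construct phases whose polynomial part is chosen by a feedback rule.

\begin{lemma}\label{lem:existence}
Let $\mathcal P$ be a compact convex set in a finite dimensional space of holomorphic polynomials, and let $\mathcal G:L^2(B_3)\to\mathcal P$ be continuous. For every $\tau>0$ there is a $\tau$-phase $\psi$ for $W$ of the form $\psi=\mathcal G(\psi)+\mathcal Cg$, where
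\[
\norm g_{L^{p'}(B_3)}+\int_{B_3}J_\psi\der x\leq C
\]
and $C$ is independent of $\tau$.
\end{lemma}
\begin{proof}
\emph{Step 1: a Beltrami equation.} By monotonicity, for $\zeta\in\C$ the equation $\xi+\A^m(z,\xi)=2\zeta$ has a unique solution $\xi$. Put $H(z,m,\zeta)=\frac12(\xi-\A^m(z,\xi))$, so that
\[
\zeta+H=\xi,\qquad\zeta-H=\A^m(\xi),\qquad\abs\zeta^2-\abs H^2=\xi\cdot\A^m(\xi).
\]
The function $H$ is measurable in $z$, continuous in $(m,\zeta)$, and zero at $\zeta=0$. By monotonicity it is $1$-Lipschitz in $\zeta$. The relation $Y=\A^m(X)$ is the case $\kappa=1$ of
\begin{equation}\label{eq:beltrami}
\psi_{\bar z}=\kappa\,\nu\,H(z,m,\ol{\psi_z}\,\nu)\quad\text{in }B_3 .
\end{equation}

First let $0<\kappa<1$. Given $\phi\in L^2(B_3)$, define $m,\nu$ by \eqref{eq:XY} with $\phi$ in place of $\psi$, and let $h=\mathcal G(\phi)$. The map
\[
g\mapsto\kappa\,\nu\,H\big(z,m,\ol{(h'+\mathcal Sg)}\,\nu\big)
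\]
is a contraction of $L^2(B_3)$. Its fixed point $g_\phi$ is bounded independently of $\phi$. It depends continuously on $\phi$, as one sees from the contraction estimate and dominated convergence along almost everywhere convergent subsequences. Thus $\phi\mapsto\mathcal G(\phi)+\mathcal Cg_\phi$ is a continuous map of $L^2(B_3)$ with relatively compact range. Schauder's theorem gives a solution $\psi_\kappa=\mathcal G(\psi_\kappa)+\mathcal Cg_\kappa\in W^{1,2}(B_3)$ of \eqref{eq:beltrami}.

\emph{Step 2: uniform bounds.} We omit the index $\kappa$ and evaluate $\xi$ and $H$ at $\zeta=\ol{\psi_z}\nu$. Then
\begin{equation}\label{eq:Jkappa}
J_\psi=\abs\zeta^2-\kappa^2\abs H^2=\xi\cdot\A^m(\xi)+(1-\kappa^2)\abs H^2 .
\end{equation}
Since $\mathcal S$ is an isometry, $\int_{B_3}\abs{\psi_z-h'}^2\leq\int_{B_3}\abs{\psi_{\bar z}}^2$. Therefore
\[
\int_{B_3}J_\psi\der x\leq2\int_{B_3}\abs{h'}\abs\zeta\der x\leq C\int_{B_3}(\abs\xi+\abs\xi^{p-1})\der x .
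\]
By \eqref{eq:Jkappa} and Young's inequality,
\begin{equation}\label{eq:apriori}
\int_{B_3}\big(\abs\xi^p+(1-\kappa)\abs H^2\big)\der x\leq C
\end{equation}
with $C$ independent of $\kappa$ and $\tau$. As $\abs g\leq\abs\zeta$, also $\norm g_{L^{p'}}\leq C$.

\emph{Step 3: the limit $\kappa\to1$.} Along a sequence $\kappa\to1$ we have $g_\kappa\rightharpoonup g$ in $L^{p'}$, and $\psi_\kappa\to\psi$ weakly in $W^{1,p'}(B_3)$, strongly in $L^2(B_3)$ and almost everywhere. Thus $\psi=\mathcal G(\psi)+\mathcal Cg$. Each $\psi_\kappa$ is quasiregular, so its components satisfy the maximum principle. By lemma~\ref{lem:uniform} the $\psi_\kappa$ are locally uniformly bounded. Hence $F_\kappa=(u_\kappa,v_\kappa)=P_\tau\circ\psi_\kappa$ converges to $F=(u,v)=P_\tau\circ\psi$ in $L^p_\loc$.

We have $X_\kappa=\xi_\kappa-(1-\kappa)H_\kappa$ and $Y_\kappa=\A^{m_\kappa}(\xi_\kappa)+(1-\kappa)H_\kappa$, and $(1-\kappa)H_\kappa\to0$ in $L^2$ by \eqref{eq:apriori}. Put $\Xi_\kappa=m_\kappa\xi_\kappa$, which is bounded in $L^p_\loc$. By \eqref{eq:chain},
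\[
\nabla u_\kappa-\Xi_\kappa\to0,\qquad-i\nabla v_\kappa-\A(\Xi_\kappa)\to0\qquad\text{in }L^2_\loc .
\]
It follows that $\Xi_\kappa\rightharpoonup\nabla u$ in $L^p_\loc$, and that both $\A(\Xi_\kappa)$ and $-i\nabla v_\kappa$ converge weakly to $-i\nabla v$ in $L^{p'}_\loc$. Moreover $\Xi_\kappa\cdot\A(\Xi_\kappa)\leq J_{F_\kappa}$ by \eqref{eq:Jkappa}. For $0\leq\chi\in C_c^\infty(B_3)$ we get
\[
\int\chi\,\Xi_\kappa\cdot\A(\Xi_\kappa)\der x\leq-\int u_\kappa\nabla\chi\cdot(-i\nabla v_\kappa)\der x\to\int\chi\nabla u\cdot(-i\nabla v)\der x .
\]
Therefore $\limsup\int\chi(\A(\Xi_\kappa)-\A(\nabla u))\cdot(\Xi_\kappa-\nabla u)\leq0$. By \eqref{eq:structure}, $\Xi_\kappa\to\nabla u$ strongly in $L^p_\loc$, and so $F$ is a $W$-pair.

It remains to see that $\psi$ is continuous. The map $F$ is continuous and locally bounded away from zero. On a small disc it takes values in a closed disc which has an evenly covered neighbourhood. The bounded Sobolev map $\psi$ then takes values in finitely many disjoint compact sheets, hence in only one of them, and so it is a continuous lift of $F$. Finally, $\xi_\kappa\to\nabla u/m=X$ almost everywhere along a subsequence. The bound for $\int J_\psi$ follows from \eqref{eq:apriori}, \eqref{eq:phasebounds} and Fatou's lemma.
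\end{proof}

\begin{lemma}\label{lem:lift}
If $\psi_1$ is a $\tau$-phase for $W_1$, then there is a $\tau$-phase $\psi_2$ for $W_2$ with $\psi_2=\psi_1$ in $\Ann$ and $\int_{B_3}J_{\psi_2}=\int_{B_3}J_{\psi_1}$.
\end{lemma}
\begin{proof}
By equivalence there is a $W_2$-pair $F_2=(u_2,v_2)$ in $B_3$ which agrees with $F_1=(u_1,v_1)=P_\tau\circ\psi_1$ in $\Ann$. Let $0\leq\chi\in C_c^\infty(B_3)$ equal $1$ on $B$, and let $\delta=\min_{\supp\chi}\abs{F_1}>0$. Choose a smooth $\eta$ on $\R^2$ which is positive for $\abs y<\delta$ and zero otherwise, and a smooth $\Phi$ with $\partial_1\Phi=\eta$. For $G=(\Phi(F_j),v_j)$ the right hand side of \eqref{eq:jacobian} does not depend on $j$. Hence
\[
\int\chi\,\eta(F_2)J_{F_2}\der x=\int\chi\,\eta(F_1)J_{F_1}\der x=0 .
\]
Thus $DF_2=0$ almost everywhere in $B\cap\{\abs{F_2}<\delta\}$. The function $\min(\abs{F_2},\delta)$ is then constant in $B$, and it equals $\delta$ near $\partial B$. So $F_2$ has no zeros. It lifts through $P_\tau$ to a phase $\psi_2$, which we may choose equal to $\psi_1$ on the connected set $\Ann$. The last claim follows from \eqref{eq:jacobian} with $G=\psi_j$.
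\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:localized}]
Let $Q$ be as in lemma~\ref{lem:compact}, and let $\mathcal Q$ be as in section~\ref{subsec:qr}. For $\phi\in\mathcal Q$ the set $\phi(K\cup L)$ has connected complement. By Runge's theorem there is a polynomial $h$ with
\begin{equation}\label{eq:runge}
\re h\circ\phi>0\ \text{on }K,\qquad\re h\circ\phi<0\ \text{on }L .
\end{equation}
This condition is open in $\phi$ and convex in $h$. A finite partition of unity on $\mathcal Q$ gives a continuous choice $\phi\mapsto h_\phi$ of polynomials of degree less than some $N\geq1$ satisfying \eqref{eq:runge}. After adding $\eps z^N$ with $\eps>0$ small, all $h_\phi$ have leading term $\eps z^N$.

Let $\Pi$ denote the polynomial part of the Laurent expansion at infinity. On polynomials of degree at most $N$, the linear map $h\mapsto\Pi(h\circ\phi)$ is triangular with unit diagonal and depends continuously on $\phi$. Let $\mathcal P$ be the convex hull of $\{\Pi(h_\phi\circ\phi):\phi\in\mathcal Q\}$. It is compact, and its elements have degree exactly $N$.

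The pairs $(h,\phi)$ with $h$ a polynomial, $\phi\in\mathcal Q$ and $\Pi(h\circ\phi)\in\mathcal P$ form a compact set. On this set the continuous map $(h,\phi)\mapsto h\circ\phi\in L^2(B_3)$ is injective, because $h\circ\phi$ and $\phi$ have the same Beltrami coefficient. Hence
\[
\mathcal G(h\circ\phi):=\Pi(h_\phi\circ\phi)
\]
defines a continuous map from a compact subset of $L^2(B_3)$ to $\mathcal P$. By Tietze's theorem and projection onto $\mathcal P$, it extends to a continuous map $\mathcal G:L^2(B_3)\to\mathcal P$.

Apply lemma~\ref{lem:existence} to $W_1$ and $\mathcal G$, and let $\tau\to\infty$. By lemma~\ref{lem:compact}, a sequence of these phases $\psi_{1,k}$ converges to a map $\psi_1=\mathcal G(\psi_1)+\mathcal Cg$ which is $Q$-quasiregular in $B_3$, with $g=(\psi_1)_{\bar z}\in L^2(B_3)$. The same formula extends $\psi_1$ to a $Q$-quasiregular map of $\C$ which is holomorphic outside $\ol{B_3}$. So $\psi_1=h\circ\phi$ with $\phi\in\mathcal Q$, and $h$ is a polynomial since $\psi_1$ grows polynomially. Now $\Pi(h\circ\phi)=\mathcal G(\psi_1)\in\mathcal P$, so the definition of $\mathcal G$ gives $\Pi(h\circ\phi)=\Pi(h_\phi\circ\phi)$. Thus $h=h_\phi$. This proves (c) and shows that $\psi_1$ is nonconstant.

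Let $\psi_{2,k}$ be given by lemma~\ref{lem:lift}, so that (a) holds. These maps are bounded in $L^1(B_3)$ by \eqref{eq:phasebounds}, the Poincar\'e inequality and their values in $\Ann$. Lemma~\ref{lem:compact} gives a subsequence converging to a quasiregular map $\psi_2$. It is nonconstant because it equals $\psi_1$ in $\Ann$.
\end{proof}

\section{Virtual conductors}\label{sec:conductors}

We continue with two equivalent densities. Since $p>2$, we regard $W^{1,p}(B)$ as a subspace of $C(\ol B)$, and weakly convergent sequences in it converge uniformly.

\begin{definition}[Matched functions]
We call $(s_1,s_2)$ a matched couple if $s_j=\re\psi_j$ for some sequences of phases satisfying (a) and (b) of theorem~\ref{thm:localized}. We write
\[
K(s_j)=\{x\in\ol B:s_j(x)\geq0\},\qquad K^\circ(s_j)=\{x\in\ol B:s_j(x)>0\}.
\]
\end{definition}

The definition is symmetric in the two media, so all statements below remain true with the indices interchanged. In particular, theorem~\ref{thm:localized} lets us prescribe the sign of either $s_1$ or $s_2$.

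The functions $s_j$ are open and agree in $\Ann$, and $\{s_j=0\}$ is a null set. By openness, every component of $B\cap\{s_j>0\}$ has a limit point on $\partial B$, and these components are dense in $B\cap K(s_j)$. Therefore, for $w\in W^{1,p}(B)$,
\begin{equation}\label{eq:values}
\nabla w=0\text{ a.e.\ in }K(s_j)\quad\Longrightarrow\quad w(K(s_j))=w(K(s_j)\cap\partial B).
\end{equation}

\begin{theorem}\label{thm:conductor}
Let $(s_1,s_2)$ be matched, and let $w_1\in W^{1,p}(B)$ take only finitely many values on $K(s_1)$. Then there is $w_2\in W^{1,p}(B)$ such that
\[
w_2=w_1\text{ on }\partial B,\qquad\nabla w_2=0\text{ a.e.\ in }K(s_2),\qquad\E_2(w_2)\leq\E_1(w_1).
\]
\end{theorem}
\begin{proof}
Assume first that $\nabla w_1$ is supported in a compact subset of $\{s_1<0\}$. Let $u_{j,k}$ be the solutions associated with the matched couple, and consider the indicator function
\[
I_k=E_j(u_{j,k}+w_1)-E_j(u_{j,k})-\ip{\Lambda_j(u_{j,k})}{w_1}.
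\]
By lemma~\ref{lem:equivalent} it does not depend on $j$. Using \eqref{eq:bregman} with $j=1$, then \eqref{eq:R} and corollary~\ref{cor:localized}(i), we get
\[
I_k\leq\int_BR_1(\nabla u_{1,k},\nabla w_1)\der x\to\E_1(w_1).
\]
Let $w_{2,k}$ be the minimizers in \eqref{eq:bregman} for $j=2$. By \eqref{eq:R}, the integrals
\[
\int_B\big(\abs{\nabla w_{2,k}}^p+\abs{\nabla u_{2,k}}^{p-2}\abs{\nabla w_{2,k}}^2\big)\der x
\]
are bounded. A subsequence converges weakly to some $w_2$ with $w_2=w_1$ on $\partial B$. Corollary~\ref{cor:localized}(iii) gives $\nabla w_2=0$ almost everywhere in $K(s_2)$. On $Z=\ol B\cap\{s_2\leq-\delta\}$ we use corollary~\ref{cor:localized}(i), \eqref{eq:R} and weak lower semicontinuity to obtain
\[
\int_ZW_2(\nabla w_2)\der x\leq\liminf_{k\to\infty}\int_ZR_2(\nabla u_{2,k},\nabla w_{2,k})\der x\leq\E_1(w_1).
\]
Letting $\delta\to0$ proves the claim in this case.

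In general, let $g_\eps(0)=0$, with $g_\eps'=0$ within distance $\eps$ of the finite set $w_1(K(s_1))$ and $g_\eps'=1$ elsewhere. The first case applies to $g_\eps\circ w_1$. These functions have energy at most $\E_1(w_1)$ and converge uniformly to $w_1$. Take a weak limit of the corresponding functions $w_2$.
\end{proof}

The next result says that partner conductors have the same relative positions in the two media. Its proof is a monotonicity test with localized potentials.

\begin{corollary}\label{cor:order}
Let $(s_1,s_2)$ and $(r_1,r_2)$ be matched.
\begin{enumerate}[(a)]
\item If $K(s_1)\cap K(r_1)=\emptyset$, then $K(s_2)\cap K^\circ(r_2)=\emptyset$.
\item If $y\in\ol B$ and $r_2(y)<0$, then there is a matched couple $(q_1,q_2)$ with $q_2(y)>0$ and $K(q_1)\cap K^\circ(r_1)=\emptyset$.
\item If $K(s_1)\subset K^\circ(r_1)$, then $K(s_2)\subset K(r_2)$.
\end{enumerate}
\end{corollary}
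\begin{proof}
(a) Let $u_{j,k}$ be the solutions associated with $(r_1,r_2)$. Choose a smooth $\chi$ equal to $1$ on $K(s_1)$ and compactly supported in $\{r_1<0\}$. By corollary~\ref{cor:localized}(i), $e_k=\chi u_{1,k}\to0$ in $W^{1,p}(B)$, and $\nabla u_{1,k}\to0$ in $L^p(\supp\chi)$. Thus $w_{1,k}=u_{1,k}-e_k$ vanishes on $K(s_1)$, and
\[
\E_1(w_{1,k})-\E_1(u_{1,k})\to0,\qquad\ip{\Lambda_1(u_{1,k})}{e_k}\to0 .
\]
Let $w_{2,k}$ be obtained from $w_{1,k}$ by theorem~\ref{thm:conductor}. It vanishes on $K(s_2)$ by \eqref{eq:values}. By lemma~\ref{lem:equivalent},
\begin{align*}
\int_BR_2\big(\nabla u_{2,k},\nabla(w_{2,k}-u_{2,k})\big)\der x
&=\E_2(w_{2,k})-\E_2(u_{2,k})+\ip{\Lambda_2(u_{2,k})}{e_k}\\
&\leq\E_1(w_{1,k})-\E_1(u_{1,k})+\ip{\Lambda_1(u_{1,k})}{e_k},
\end{align*}
which tends to zero. The difference $w_{2,k}-u_{2,k}$ equals $-e_k$ on $\partial B$, so it tends to zero uniformly by \eqref{eq:R} and Morrey's inequality. Hence $u_{2,k}\to0$ uniformly on $K(s_2)$.

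By corollary~\ref{cor:localized}(ii), there is no point of $B$ where both $s_2$ and $r_2$ are positive. Since $s_2$ is open, $K(s_2)\cap K^\circ(r_2)$ does not meet $B$. It does not meet $\partial B$ either, since $s_1=s_2$ and $r_1=r_2$ there.

(b) As $r_2$ is open, every component of $\ol B\cap\{r_2<0\}$ meets $\partial B$. So $K(r_2)\cup\{y\}$ has connected complement. Theorem~\ref{thm:localized} gives a matched couple with $q_2(y)>0$ and $K(q_2)\cap K(r_2)=\emptyset$. Now apply (a) with the indices interchanged.

(c) Suppose $y\in K(s_2)$ and $r_2(y)<0$, and take $(q_1,q_2)$ from (b). Then $K(s_1)\cap K(q_1)=\emptyset$ but $y\in K(s_2)\cap K^\circ(q_2)$, contradicting (a).
\end{proof}

\section{Transfer of monotone functions}\label{sec:transfer}

\begin{definition}[Monotone function]
We write $w\in\M$ if $w\in W^{1,p}(B)$ and, for every $t\in\R$, every component of the subsets $\{w>t\}$ and $\{w<t\}$ of $\ol B$ meets $\partial B$.
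\end{definition}

For example, a Lipschitz function which is nondecreasing in some fixed direction belongs to $\M$.

\begin{theorem}\label{thm:transfer}
If $W_1$ and $W_2$ are equivalent, there is a map $T:\M\to\M$ with the following properties.
\begin{enumerate}[(a)]
\item $Tw=w$ on $\partial B$ and $\E_2(Tw)=\E_1(w)$.
\item $T$ preserves order, $T(-w)=-Tw$, and $T(g\circ w)=g\circ Tw$ for every nondecreasing Lipschitz function $g$.
\item If $w$, $w'$, $\min(w,w')$ and $\max(w,w')$ all belong to $\M$, then
\[
T\min(w,w')=\min(Tw,Tw'),\qquad T\max(w,w')=\max(Tw,Tw').
\]
\end{enumerate}
\end{theorem}

We first check that theorem~\ref{thm:localized} can be applied to level sets.

\begin{lemma}\label{lem:bands}
If $w\in\M$ and $I$ is a finite union of closed intervals, possibly unbounded, then $\C\setminus w^{-1}(I)$ is connected.
\end{lemma}
\begin{proof}
It suffices to show that each component $V$ of a set $\{a<w<b\}$ meets $\partial B$. Suppose it does not. Then $V$ is an open subset of $B$, and $w$ takes only the values $a$ and $b$ on $\partial V$. Let $V_\infty$ be the unbounded component of $\C\setminus\ol V$. Since $\ol V$ is a plane continuum, $\partial V_\infty\subset\partial V$ is connected. So $w$ is constant on $\partial V_\infty$, say $w=a$. The component of $\{w>a\}$ containing $V$ avoids $\partial V_\infty$, so it is disjoint from $\ol{V_\infty}\supset\partial B$. This contradicts $w\in\M$. If $w=b$ on $\partial V_\infty$, use $\{w<b\}$ instead.
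\end{proof}

Applying theorem~\ref{thm:localized} to $K=\{y\}$ and $L=\{w\leq t\}$ with $t<w(y)$, we see that for $w\in\M$, $y\in\ol B$ and $j=1,2$,
\begin{equation}\label{eq:sup}
w(y)=\sup\Big\{\min_{K(s_j)}w:\ (s_1,s_2)\text{ matched},\ s_j(y)>0\Big\}.
\end{equation}
Next we transfer the truncations $[w]_a^b=\min(\max(w,a),b)$.

\begin{lemma}\label{lem:slices}
Let $w\in\M$. For all $a<b$ there is $f_{a,b}\in W^{1,p}(B)$, with values in $[a,b]$, such that:
\begin{enumerate}[(i)]
\item $f_{a,b}=[w]_a^b$ on $\partial B$ and $\E_2(f_{a,b})\leq\E_1([w]_a^b)$.
\item For every matched couple $(s_1,s_2)$, one has $f_{a,b}=b$ on $K(s_2)$ if $w\geq b$ on $K(s_1)$, and $f_{a,b}=a$ on $K(s_2)$ if $w\leq a$ on $K(s_1)$.
\item If $a<b<a'<b'$, then at every point of $\ol B$ either $f_{a,b}=b$ or $f_{a',b'}=a'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eps>0$ be small. By lemma~\ref{lem:bands} and theorem~\ref{thm:localized} there is a matched couple $(r_1,r_2)$ with $r_1>0$ on $\{w\leq a\}\cup\{w\geq b\}$ and $r_1<0$ on $\{a+\eps\leq w\leq b-\eps\}$. The function $[w]_{a+\eps}^{b-\eps}$ takes at most two values on $K(r_1)$. Let $f^\eps$ be the function obtained from it by theorem~\ref{thm:conductor}, truncated to the interval $[a,b]$.

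If $w\geq b$ on $K(s_1)$, then $K(s_2)\subset K(r_2)$ by corollary~\ref{cor:order}(c). So $\nabla f^\eps=0$ almost everywhere in $K(s_2)$, and \eqref{eq:values} gives $f^\eps=b-\eps$ there. Likewise $f^\eps=a+\eps$ on $K(s_2)$ if $w\leq a$ on $K(s_1)$. A weak limit of $f^\eps$ as $\eps\to0$ satisfies (i) and (ii).

For (iii), choose a matched couple $(r_1,r_2)$ with $r_1>0$ on $\{w\leq b\}$ and $r_1<0$ on $\{w\geq a'\}$. Let $y\in\ol B$. If $r_2(y)\geq0$, then $f_{a',b'}(y)=a'$ by (ii), because $w<a'$ on $K(r_1)$. If $r_2(y)<0$, take $(q_1,q_2)$ from corollary~\ref{cor:order}(b). Then $w>b$ on $K(q_1)$, so $f_{a,b}(y)=b$ by (ii).
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:transfer}]
\emph{Step 1: construction.} For $w\in\M$ let $\mathcal Z(w)$ be the set of all $f\in W^{1,p}(B)$ such that $f=w$ on $\partial B$ and
\begin{equation}\label{eq:constraint}
\min_{K(s_1)}w\leq f\leq\max_{K(s_1)}w\quad\text{on }K(s_2)
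\end{equation}
for every matched couple $(s_1,s_2)$. This set is convex and weakly closed. We claim that it contains a function with $\E_2(f)\leq\E_1(w)$.

Given $\delta>0$, choose finitely many disjoint intervals $[a_i,b_i]\subset[\min w,\max w]$ of length at most $\delta$, leaving uncovered a set of length at most $\delta$. Put
\[
f^\delta=\min w+\sum_i(f_{a_i,b_i}-a_i).
\]
By lemma~\ref{lem:slices}(iii), at almost every point at most one term has nonzero gradient. Hence
\[
\E_2(f^\delta)=\sum_i\E_2(f_{a_i,b_i})\leq\sum_i\E_1([w]_{a_i}^{b_i})\leq\E_1(w).
\]
By (i) and (ii) of the same lemma, $f^\delta$ satisfies the boundary condition and \eqref{eq:constraint} up to an error $2\delta$. A weak limit as $\delta\to0$ proves the claim.

Let $Tw$ be the minimizer of $\E_2$ on $\mathcal Z(w)$. Suppose that a component $V$ of $\{Tw>t\}$ does not meet $\partial B$. Replacing $Tw$ by $t$ on $V$ strictly lowers the energy and preserves the upper bounds in \eqref{eq:constraint}. It also preserves the lower bounds. Indeed, if $K(s_2)$ meets $V$, then so does a component of $B\cap\{s_2>0\}$. The closure of this component is a connected subset of $K(s_2)$ reaching $\partial B$. It therefore meets $\partial V$, where $Tw=t$, and so $t\geq\min_{K(s_1)}w$. This contradicts minimality. The sets $\{Tw<t\}$ are treated in the same way, so $Tw\in\M$.

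\emph{Step 2: properties (a) and (b).} Interchanging the media gives a map $T':\M\to\M$. By \eqref{eq:constraint},
\[
\min_{K(s_1)}T'Tw\geq\min_{K(s_2)}Tw\geq\min_{K(s_1)}w,
\]
and the reverse inequalities hold for the maxima. Formula \eqref{eq:sup}, applied to $\pm w$ and $\pm T'Tw$, shows that $T'Tw=w$. Since neither $T$ nor $T'$ increases energy, (a) follows. We also obtain
\begin{equation}\label{eq:minmax}
\min_{K(s_2)}Tw=\min_{K(s_1)}w,\qquad\max_{K(s_2)}Tw=\max_{K(s_1)}w
\end{equation}
for every matched couple. Property (b) follows at once from \eqref{eq:minmax} and \eqref{eq:sup} with $j=2$.

\emph{Step 3: property (c).} Put $f=T\min(w,w')$ and $f_*=\min(Tw,Tw')$. By (b), $f\leq f_*$. We claim that $f$ is locally constant on the open set $\{f<f_*\}\subset B$.

Let $f(y)<t<f_*(y)$, and let $V$ be the component of $\{f_*>t\}$ containing $y$. Suppose that $f(y')>f(y)$ for some $y'\in V$, and choose $t'$ with $f(y)<t'<\min(f(y'),t)$. The component $V'$ of $\{f_*>t'\}$ containing $V$ also contains the component of $\{f>t'\}$ through $y'$. Since $f\in\M$, it follows that $V'$ meets $\partial B$. Theorem~\ref{thm:localized}, with $K=\{y\}$ and $L=\ol B\setminus V'$, gives a matched couple with $s_2(y)>0$ and $K(s_2)\subset V'$. By \eqref{eq:minmax}, both $w$ and $w'$ exceed $t'$ on $K(s_1)$. Applying \eqref{eq:minmax} to $\min(w,w')$ gives $f(y)>t'$, a contradiction. Thus $f\leq f(y)<t$ on $V$. The same argument now applies to any other point of $V$ in place of $y$, so $f$ is constant on $V$.

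Consequently $\nabla f=0$ on $\{f<f_*\}$, and $\nabla f=\nabla f_*$ almost everywhere on $\{f=f_*\}$. So $\E_2(f)\leq\E_2(f_*)$. Equality forces $\nabla f=\nabla f_*$ almost everywhere, and hence $f=f_*$, as the boundary values agree. The symmetric argument applies to the maximum. Using (a), we get
\begin{align*}
\E_1(w)+\E_1(w')&=\E_2(T\min(w,w'))+\E_2(T\max(w,w'))\\
&\leq\E_2(\min(Tw,Tw'))+\E_2(\max(Tw,Tw'))\\
&=\E_2(Tw)+\E_2(Tw')=\E_1(w)+\E_1(w').
\end{align*}
Equality holds throughout, which proves (c).
\end{proof}

\section{The change of variables}\label{sec:change}

\begin{theorem}\label{thm:disc}
Let $p>2$, and let $W_1,W_2\in\W_p(\C)$ be equivalent. Then $W_2=\Psi^*W_1$ almost everywhere in $B$ for some bi-Lipschitz homeomorphism $\Psi:\ol B\to\ol B$ which is the identity on $\partial B$.
\end{theorem}
\begin{proof}
Let $x_1,x_2$ be the coordinate functions, and define $\Psi=(Tx_1,Tx_2)$. This map belongs to $W^{1,p}(B)$ and is the identity on $\partial B$.

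\emph{Step 1: $T$ as a composition operator.} Let $w$ be a Lipschitz function on $\R^2$ which is nondecreasing in both variables. Fix $y\in\ol B$, write $\Psi(y)=(a,b)$, and put $g(t)=w(a+t,b+t)$. Then
\[
g(\min(x_1-a,x_2-b))\leq w\leq g(\max(x_1-a,x_2-b)),
\]
and all the functions involved belong to $\M$. Applying $T$ and evaluating at $y$, we get $g(0)\leq Tw(y)\leq g(0)$ from theorem~\ref{thm:transfer}(b) and (c). That is,
\begin{equation}\label{eq:composition}
Tw=w\circ\Psi .
\end{equation}
Since $T(-x_l)=-Tx_l$, the same holds for all Lipschitz $w$ which are nondecreasing or nonincreasing in each variable separately. In particular $\xi\cdot\Psi=T(\xi\cdot x)\leq2\abs\xi$ for all $\xi$, so $\Psi(\ol B)\subset\ol B$.

\emph{Step 2: localization of the energy identity.} For a bounded Borel vector field $\eta$ on $\ol B$ put
\[
\Delta(\eta)=\int_BW_2\big(y,D\Psi(y)^T\eta(\Psi(y))\big)\der y-\int_BW_1(x,\eta(x))\der x .
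\]
This functional is additive on fields supported on disjoint sets, and continuous under bounded pointwise convergence. By \eqref{eq:composition} and theorem~\ref{thm:transfer}(a), $\Delta(\nabla w)=0$ for every Lipschitz $w\in C^1(\R^2)$ whose two partial derivatives never vanish.

Let $\xi$ have nonzero components, let $\chi\in C_c^\infty(\R^2)$ with $0\leq\chi\leq1$, and let $g$ be smooth and $1$-periodic with $g'>-1$. For small $\eps$ we may take
\[
w(x)=\xi\cdot x+\eps\chi(x)\,g(\xi\cdot x/\eps+\vartheta).
\]
Integrating over $\vartheta\in(0,1)$ and letting $\eps\to0$ gives
\[
\int_0^1\Delta\big((1+\chi g'(\vartheta))\xi\big)\der\vartheta=0 .
\]
Let $\chi$ increase to the characteristic function $1_U$ of an open set, and let $1+g'$ converge boundedly and almost everywhere to $\lambda^{-1}1_{(0,\lambda)}$, where $0<\lambda<1$. We obtain $\lambda\Delta(\lambda^{-1}\xi1_U)+\Delta(\xi1_{U^c})=0$. Subtracting $\Delta(\xi)=0$ and replacing $\xi$ by $\lambda\xi$, we find
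\[
\Delta(\xi1_U)=\lambda^{-1}\Delta(\lambda\xi1_U)=O(\lambda^{p-1})\qquad\text{as }\lambda\to0 .
\]
Thus the finite signed measure $U\mapsto\Delta(\xi1_U)$ vanishes. By continuity this holds for all $\xi$, and so
\begin{equation}\label{eq:measure}
\int_{\Psi^{-1}(U)}W_2(y,D\Psi^T\xi)\der y=\int_UW_1(x,\xi)\der x
\end{equation}
for all Borel sets $U\subset\ol B$. Approximation by simple functions gives $\Delta(\eta)=0$ for every $\eta$.

\emph{Step 3: $\Psi$ is a homeomorphism.} Step 2 shows that $\E_2(w\circ\Psi)=\E_1(w)$ for all $w\in C^1(\ol B)$. By density and weak lower semicontinuity, $w\circ\Psi\in W^{1,p}(B)$ and $\E_2(w\circ\Psi)\leq\E_1(w)$ for all $w\in W^{1,p}(B)$. Let $u_1,u_2\in W^{1,p}(B)$ be solutions for $W_1,W_2$ with the same boundary value $f$. Then $u_1\circ\Psi$ has boundary value $f$ and energy at most $E_1(f)=E_2(f)$. Hence $u_2=u_1\circ\Psi$.

Interchanging the media gives a map $\Psi'$ with $u_1=u_2\circ\Psi'$. So $u_1=u_1\circ\Psi\circ\Psi'$ and $u_2=u_2\circ\Psi'\circ\Psi$ for all solutions. By corollary~\ref{cor:separate}, $\Psi'=\Psi^{-1}$.

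\emph{Step 4: conclusion.} Maps in $W^{1,p}(B)$ with $p>2$ take null sets to null sets and satisfy the area formula~\cite{MM}. Since $\Psi$ is a homeomorphism, the right hand side of \eqref{eq:measure} is the integral of $W_1(\Psi,\xi)\abs{J_\Psi}$ over $\Psi^{-1}(U)$. Therefore
\begin{equation}\label{eq:pointwise}
W_2(y,D\Psi(y)^T\xi)=W_1(\Psi(y),\xi)\abs{J_\Psi(y)}
\end{equation}
for almost every $y$ and all $\xi$. In particular $\abs{D\Psi}^p\leq C\abs{J_\Psi}\leq C\abs{D\Psi}^2$. As $p>2$, the derivative $D\Psi$ is bounded, so $\Psi$ is Lipschitz. The same applies to $\Psi^{-1}=\Psi'$. Now \eqref{eq:pointwise} says that $W_2=\Psi^*W_1$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:main}]
If $W_2=\Psi^*W_1$, then $w\mapsto w\circ\Psi$ is a bijection of $W^{1,p}(\Omega)$ which preserves boundary values and carries the first energy to the second. So the minimal energies agree, and so do their derivatives, the DN maps.

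Conversely, let $\Lambda_{W_1}=\Lambda_{W_2}$. The extended densities are equivalent by lemma~\ref{lem:equivalent}. If $p>2$, theorem~\ref{thm:disc} gives $W_2=\Psi^*W_1$ in $B$. If $p<2$, apply that theorem to $W_1^\flat$ and $W_2^\flat$. The resulting map $\Psi$ preserves orientation since it fixes $\partial B$, so \eqref{eq:dualpull} again gives $W_2=\Psi^*W_1$ in $B$.

In both cases, let $u_1$ be a $W_1$-solution in $B_3$. Then $u_1\circ\Psi$ is the $W_2$-solution in $B$ with the same boundary value. By lemma~\ref{lem:equivalent}(a), this solution equals $u_1$ in $B\setminus\ol\Omega$. Corollary~\ref{cor:separate} shows that $\Psi$ is the identity in $B\setminus\ol\Omega$, and by continuity on $\partial\Omega$. Hence $\Psi$ maps $\ol\Omega$ onto itself.
\end{proof}

\begin{proof}[Proof of corollaries~\ref{cor:metric} and~\ref{cor:isotropic}]
The density associated with a metric $g$ is $\frac1p(G\xi\cdot\xi)^{p/2}$, where $G=(\det g)^{1/p}g^{-1}$. Its pullback by $\Psi$ is the density associated with $\Psi^*g$. Since $\det G=(\det g)^{2/p-1}$ and $p\neq2$, the density determines $g$. This proves corollary~\ref{cor:metric}.

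If both densities are radial in $\xi$, they are strictly increasing in $\abs\xi$. Then $W_2=\Psi^*W_1$ shows that $D\Psi^T$ maps circles to circles almost everywhere. Thus the orientation preserving Lipschitz map $\Psi$ is holomorphic. It is the identity on $\partial\Omega$, hence in $\Omega$.
\end{proof}

\begin{remark}
The assumption $p\neq2$ is essential to the method. It enters in corollary~\ref{cor:localized}(iii), where large fields produce conductors, and in the Lipschitz bound for $\Psi$. For $p=2$ the changes of variables which preserve the DN map need only be quasiconformal. The proof also relies on stream functions and on the existence of an energy, so it does not cover higher dimensions or non-variational current laws.
\end{remark}

\end{document}
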